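\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sa}{\mathsf a}
\newcommand{\sr}{\mathsf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\Qc}{Q_{\mathrm{con}}}
\newcommand{\TC}{\mathsf{TC}}

\begin{document}

\title[Unbounded solutions near Taylor-Couette flow]{Unbounded vorticity gradient for all non-radial solutions of the 2D Euler equation near Taylor-Couette flow}
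\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Euler equation in an annulus, for smooth vorticities that are flat at the boundary. We prove that the Taylor-Couette flow has a neighborhood, in a norm of finite order, in which \emph{every} non-radial datum generates a solution with unbounded vorticity gradient. Hence no non-radial time periodic or quasi-periodic solution passes through it. Smallness is assumed at one instant only, and the growth is at least linear if the vorticity has a strict local extremum. For data whose level curves are arranged as in the rotating waves of Castro and Lear, unboundedness holds in $H^s$ for all $s>3/2$, and this exponent is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

\subsection{Motivation and background}
Smooth solutions of the 2D Euler equation exist for all time \cite{W,K}, and two opposite kinds of behavior are known. Some solutions keep their shape or return to it, as rotating waves and quasi-periodic solutions do. In others the vorticity is drawn into ever thinner filaments and its gradient is unbounded. Yudovich \cite{Y} conjectured that the second behavior is typical; see the survey \cite{DE}. Near a given equilibrium one would like to know exactly which data belong to each class.

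Castro and Lear \cite{CL2} showed that non-radial time periodic vorticities come arbitrarily close to the Taylor-Couette flow in $H^s$, $s<3/2$. Whether this can happen in stronger norms is a basic question for inviscid damping. As Lin and Zeng \cite{LZ} pointed out for Couette flow, damping in a neighborhood requires the absence of non-trivial periodic and quasi-periodic solutions there. For steady and traveling waves this is an elliptic problem, which they solved. For general orbits there is a further obstacle: higher norms are not conserved, so an orbit can be small at one instant and very large at another.

We prove that, in a norm of high but finite order, the only bounded orbits that come close to the Taylor-Couette flow, even once, are the radial ones.

\subsection{The Taylor-Couette flow}
In the annulus $\{r_1\le r\le r_2\}$, with $0<r_1<r_2<\infty$, consider
\begin{equation}\label{euler}
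\p_t\omega+u\cdot\nabla\omega=0,\qquad \operatorname{curl}u=\omega,\qquad \operatorname{div}u=0,\qquad u\cdot n|_{r=r_1,r_2}=0.
\end{equation}
The velocity is determined by $\omega$ and by the conserved circulation $\Gamma=\frac1{2\pi}\oint_{r=r_1}u\cdot dl$. The Taylor-Couette flow is
\[
u^\theta_{\TC}=Ar+\frac Br,\qquad \omega_{\TC}=2A,\qquad \Gamma_{\TC}=Ar_1^2+B .
\]
We always assume $B\neq0$, so that it is not a rigid rotation.

\subsection{Main result}
We call a smooth vorticity \emph{flat} if its gradient vanishes to infinite order on the boundary. This includes all perturbations of $2A$ with compact support in the open annulus. A \emph{regular curve} of a flat vorticity is a connected component of a level set on which the gradient does not vanish. It is a simple closed curve, either \emph{contractible} or \emph{essential} (it surrounds the hole).

\begin{theorem}\label{main}
There is $\delta=\delta(r_1,r_2,B)>0$ with the following property. Let $\omega$ solve \eqref{euler} with a flat datum $\omega_0$ such that
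\[
\|\omega_0-2A\|_{C^{100}}\le\delta,\qquad |\Gamma-\Gamma_{\TC}|\le\delta .
\]
\begin{enumerate}
\item[(i)] If $\omega_0$ is not radial, then $\sup_{t\in\R}\|\nabla\omega(t)\|_{L^p}=\infty$ for every $p>1$.
\item[(ii)] If $\omega_0$ has a contractible regular curve, for instance if it has a strict local extremum, then
\[
\|\nabla\omega(t)\|_{L^1}\ge c|t|-C\qquad\text{for all }t\in\R .
\]
\item[(iii)] If it has none, there is a radial function $\omega_*$ such that, for all $t_1<t_2$,
\[
\int_{t_1}^{t_2}\|\omega(t)-\omega_*\|_{L^1}^2\,dt\le C\big(\|\nabla\omega(t_1)\|_{L^1}+\|\nabla\omega(t_2)\|_{L^1}\big).
\]
In particular, the bound in \textup{(ii)} still holds if $\int r^2\omega_0\ne\int r^2\omega_*$.
\end{enumerate}
Here $c,C>0$ depend on the datum. The conclusions remain true if the $C^{100}$ bound is satisfied only by $\omega_0\circ\varphi$, for some area preserving diffeomorphism $\varphi$ isotopic to the identity.
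\end{theorem}

\begin{corollary}
Under these assumptions, a solution which is periodic, quasi-periodic or almost periodic in time with values in $W^{1,p}$, $p>1$, is a steady radial flow.
\end{corollary}

The number $100$ is not optimal. For a class of data that contains the waves of \cite{CL2} we obtain the optimal exponent.

\begin{theorem}\label{sharp}
Let $s>3/2$ and $N\ge1$. There is $\delta=\delta(r_1,r_2,B,s,N)>0$ with the following property. Let $\omega_0$ be flat, and suppose that $\{\nabla\omega_0\ne0\}$ is a union of essential regular curves and has at most $N$ connected components. If $\|\omega_0-2A\|_{H^s}\le\delta$ and $|\Gamma-\Gamma_{\TC}|\le\delta$, then \textup{(i)} and \textup{(iii)} of Theorem \ref{main} hold.
\end{theorem}

The waves of \cite{CL2} have this structure with $N=2$, so Theorem \ref{sharp} is false for $s<3/2$. (Their normalization of the mean flow implies $|\Gamma-\Gamma_{\TC}|\le C\|\omega-2A\|_{L^1}$, by \eqref{mean} below.)

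\begin{remark}
Both theorems hold, with the same proofs, near Couette flow in the periodic channel, where no condition on $\Gamma$ is needed. There the linear rate cannot be improved, since it is the rate of the Gevrey solutions of \cite{IJ}.
\end{remark}

\begin{remark}
We do not prove inviscid damping, and we do not treat data that are not flat. We do not know the optimal exponent for general data. When (ii) does not apply, (i) asserts growth in at least one direction of time.
\end{remark}

\subsection{Steady states and their stability}
Near Couette flow, non-shear steady states exist in $H^s$ for $s<3/2$, and traveling waves are shear flows for $s>3/2$ \cite{LZ}. See \cite{CL1} for traveling waves with speed of order one, \cite{GLQ} for the infinite channel, and \cite{HN} for the rigidity of steady flows in an annulus. Non-trivial quasi-periodic solutions are known in other settings \cite{CF,BHM}.

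For small Gevrey perturbations of Couette flow the dynamics is completely described by inviscid damping \cite{BM,IJ}. The estimates behind this theory fail at lower regularity \cite{DM}, and for Sobolev data damping has been established on long but finite time intervals \cite{GL}. Our proof uses no control of higher norms at positive times.

\subsection{Loss of regularity in the literature}
Unbounded gradient growth is known for special data and for certain open sets of data \cite{N,KS,JYZ}. The work closest to ours is that of Drivas, Elgindi and Jeong \cite{DEJ}. They proved that twisting is stable in annular domains, and deduced growth for generic data near stable non-isochronal steady states. Alazard and Said \cite{AS} proved growth for a dense $G_\delta$ set of data on the torus. A statement on generic data cannot exclude periodic orbits, and the waves of \cite{CL2} show that twisting alone does not exclude them. In Theorem \ref{main}(i) the exceptional set consists of the radial flows only.

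\subsection{Tools and ideas behind the proof}
The smallness of the $C^{100}$ norm is lost immediately. We therefore convert it into information on the areas enclosed by the level curves, which is conserved. We then use two functionals, both bounded in terms of the length of these curves.

The first one, $\cV$, is an average of the action along the essential curves. It is a nonlinear version of the identity $\frac d{dt}\int\p_x^{-1}\zeta\,\p_y\zeta=\int\zeta^2$ for mean-free solutions of $\p_t\zeta+y\p_x\zeta=0$. Its derivative controls how far these curves are from circles, and hence the non-radial velocity that they generate.

The second one, $\cW$, measures the winding of a disc bounded by a contractible curve around its own translates in the universal cover. If the disc has area $\sa$, then $\cW$ grows linearly unless the non-radial velocity has size about $\sa^2$, as in a cat's eye. We take $\sa$ maximal and show that the velocity not controlled by $\cV$ is $O(\delta\sa^{2.06})$. So the disc cannot be trapped.

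Averaged actions and two-point winding numbers are the classical ways of computing the Calabi invariant \cite{C,GG}, and related integrals appear in \cite{DEJ}. Obtaining rigidity by averaging over a family of invariant curves goes back to Hopf \cite{H}; see also \cite{B}. Our analysis of the datum uses Yomdin's quantitative Sard theorem \cite{Yo} and a coarse nodal count as in \cite{BP}.

\subsection{Notation and organization of the paper}
We write $\T=\R/2\pi\Z$ and fix
\[
k=100,\qquad p_0=1.01 .
\]
In the proofs, $c,C>0$ depend only on $r_1,r_2,B$, and on $s,N$ in the case of Theorem \ref{sharp}. Constants that also depend on the datum are written $C_Q$.

Section \ref{s2} describes the vorticity through its level curves, and Section \ref{s3} contains the estimates on the datum. The two functionals are studied in Sections \ref{s4} and \ref{s5}, and the theorems are proved in Section \ref{s6}. The Appendix collects two auxiliary lemmas.

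\section{Formulation of the problem}\label{s2}

\subsection{The mean flow}
Set $x=\theta$, $y=r^2/2$ and $z=(x,y)\in M=\T\times[y_1,y_2]$. The area element is $dz=dx\,dy$. From now on lengths, gradients and norms refer to these variables; they are equivalent to the Euclidean ones. The particles move according to
\[
\dot x=\Psi_y,\qquad \dot y=-\Psi_x,\qquad \Delta\Psi:=\p_y(2y\Psi_y)+\frac1{2y}\Psi_{xx}=\omega,
\]
and $\Psi$ is constant on each boundary circle. Let $P$ be the average in $x$, and write $\Psi=\bar\Psi(t,y)+\psi$ with $\bar\Psi=P\Psi$. Then
\begin{equation}\label{mean}
\bar\Psi_y=A+\frac1{2y}\Big(B+\Gamma-\Gamma_{\TC}+\int_{y_1}^yP(\omega-2A)\Big).
\end{equation}
After a reflection we may assume $B<0$. Since $\|\omega-2A\|_{L^\infty}\le C\delta$ for all time, for small $\delta$ we have
\begin{equation}\label{twist}
\bar\Psi_{yy}\ge\kappa:=\frac{|B|}{4y_2^2}\qquad\text{for all }t .
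\end{equation}
If $\Delta^{-1}$ denotes the inverse with Dirichlet conditions, then for any function $g(y)$,
\begin{equation}\label{psi}
\psi=(1-P)\Delta^{-1}\big(\omega-g(y)\big).
\end{equation}

Let $X_t$ be the flow map composed with $\varphi$ (in Theorem \ref{sharp}, $\varphi=\mathrm{id}$). We write
\[
\omega(t)=2A+\delta Q_t,\qquad Q_t=Q\circ X_t^{-1}.
\]
Thus $\|Q\|_{C^k}\le1$ in Theorem \ref{main}, and $\|Q\|_{H^s}\le1$ in Theorem \ref{sharp}. We extend $Q$ by constants to a smooth function on $\T\times\R$.

\subsection{The level curves of the vorticity}
The flow of $\nabla Q/|\nabla Q|^2$ embeds each regular curve of $Q$ in a one-parameter family of regular curves that fills a neighborhood of it. We put
\[
\sa:=\sup\{\text{area of a disc bounded by a contractible regular curve of }Q\},
\]
with $\sa=0$ if there is no such curve.

We label an essential regular curve by the number $I$ such that the region between it and $\{y=y_1\}$ has area $2\pi(I-y_1)$. We call the curve $\gamma_I$ and the open region $D_I$. Different curves have different labels, and the labels form an open set $\cO\subset(y_1,y_2)$, whose components we call \emph{bands}. The function $F(I):=Q|_{\gamma_I}$ is smooth on $\cO$, and by the coarea formula
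\begin{equation}\label{period}
|F'(I)|=\frac{2\pi}{T(I)},\qquad T(I):=\oint_{\gamma_I}\frac{ds}{|\nabla Q|}.
\end{equation}
So $F$ is strictly monotone on each band and $0<|F'|\le\|\nabla Q\|_{L^\infty}$. We set $F'=0$ outside $\cO$.

Let $Q^-$ be the value of $Q$ on $\{y=y_1\}$. For a regular value $\lambda$, the function $\one_{Q>\lambda}-\one_{Q^->\lambda}$ is a signed sum with one term for each curve at level $\lambda$. An essential curve contributes $\operatorname{sgn}F'(I)\,\one_{M\setminus D_I}$, and a contractible one contributes $\pm$ the indicator of its disc. The signs of nested discs alternate. Integrating in $\lambda$ and using Sard's theorem, we obtain
\begin{equation}\label{layer}
Q=Q^-+\int_\cO F'(I)\one_{M\setminus D_I}\,dI+\Qc,\qquad |\Qc|\le\int\one_{E_\lambda}\,d\lambda,
\end{equation}
where $E_\lambda$ is the union of the discs at level $\lambda$. In particular $|\Qc|\le C$, and $\Qc=0$ if $\sa=0$.

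Let $\gamma_I(t)$ and $D_I(t)$ be the images under $X_t$, and $U_t=\bigcup_{I\in\cO}\gamma_I(t)$. We regard $I$ as a function on $U_t$; it maps $dz$ to $2\pi\,dI$. Define
\[
\chi_I:=\one_{D_I(t)}-\one_{y<I},\qquad e(I):=\int_M|\chi_I|\,|y-I|\,dz,\qquad \Phi(y):=Q^-+\int_{y_1}^yF' .
\]
The function $\chi_I$ has integral zero and the sign of $y-I$. From \eqref{layer},
\begin{equation}\label{layert}
Q_t=\Phi(y)-\int_\cO F'(I)\chi_I\,dI+\Qc\circ X_t^{-1}.
\end{equation}

\subsection{Admissible weights}
\begin{definition}\label{adm}
Let $f\ge0$ be a Lipschitz function on $[y_1,y_2]$ that vanishes outside $\cO$, and let $\cG\subset\{f>0\}$ be open. The pair $(f,\cG)$ is \emph{admissible} if $f\le C_Q|F'|$ and
\[
\|f\|_{L^\infty}+\int_{\{f>0\}}\frac{f'^2}{f}\,dI+\int_\cG\frac{F'^2}{f}\,dI\le C .
\]
\end{definition}

Given such a pair, we write \eqref{layert} as
\begin{equation}\label{split}
Q_t=\Phi(y)+h+\sr,\qquad h:=-\int_\cG F'\chi_I\,dI,\qquad \sr:=\Qc\circ X_t^{-1}-\int_{\cO\setminus\cG}F'\chi_I\,dI .
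\end{equation}

\section{Geometry of the level curves}\label{s3}
In this section $\|Q\|_{C^k}\le1$, and we set $\tau_*:=\sa^{7/3}$. The goal is the following result.

\begin{proposition}\label{weight}
There is an admissible pair $(f,\cG)$ such that $\|\sr\|_{L^{p_0}}\le C\sa^{2.06}$ for all $t$. If $\sa=0$, then $\cG=\cO$.
\end{proposition}

\subsection{Critical points are almost degenerate}
Let $\nu(z)$ be the smaller of the absolute values of the eigenvalues of $\nabla^2Q(z)$.

\begin{lemma}\label{degenerate}
For all $z$, we have $\nu(z)\le C\big(|\nabla Q(z)|^{1/2}+\sa^{1/3}\big)$.
\end{lemma}

\begin{proof}
If $\nu(z)>C_1|\nabla Q(z)|^{1/2}$ with $C_1$ large, then $w\mapsto w-(\nabla^2Q(z))^{-1}\nabla Q(z+w)$ is a contraction of the ball $|w|\le2\nu(z)/C_1^2$. Its fixed point gives a critical point $z_*$ with $\nu(z_*)\ge\nu(z)/2$. So it suffices to prove $\sa\ge c\nu^3$ at a critical point $z_*$ with $\nu=\nu(z_*)>0$. This point is at distance at least $c\nu$ from $\p M$, where the Hessian vanishes.

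Suppose that $\lambda$ is a regular value and $V$ is a component of $\{Q\neq\lambda\}$ whose closure contains no essential loop. Then $\overline V$ does not meet $\p M$, because $Q$ is constant on each boundary circle. It is bounded by contractible regular curves, one of which encloses it. Hence $|V|\le\sa$. We look for such a $V$ containing a disc of radius $c\nu^{3/2}$. Let $\varrho=c_1\nu$ with $c_1$ small.

\emph{Extremum.} Say that $z_*$ is a maximum. By Taylor's formula, $Q\le Q(z_*)-\nu\varrho^2/4$ on the circle $|z-z_*|=\varrho$, while $Q>Q(z_*)-\nu\varrho^2/8$ on a disc of radius $c\nu^{3/2}$ around $z_*$. Any regular value between these two numbers gives the required $V$.

\emph{Saddle.} Consider the four segments of length $\varrho$ that leave $z_*$ along the eigendirections, in cyclic order. On them, except at $z_*$, the function $Q-Q(z_*)$ has alternating signs. Moreover, $|Q-Q(z_*)|\ge c\nu^3$ on the discs of radius $c\nu^{3/2}$ around their endpoints. Let $V_1,\dots,V_4$ be the components of $\{Q\ne Q(z_*)\}$ that contain these discs. We claim that some $V_j$ contains no essential loop.

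Suppose that all of them contain one. If $V_1\ne V_3$, then $V_1,V_2,V_3$ contain three disjoint essential simple loops, and the middle one separates the other two. This is impossible, since those two can be joined through $z_*$ inside their own components. So $V_1=V_3$, and likewise $V_2=V_4$. We then have a loop in $V_1\cup\{z_*\}$ and a loop in $V_2\cup\{z_*\}$ that meet only at $z_*$, and cross there. This cannot happen in a planar domain, which proves the claim.

Finally, choose a regular value $\lambda$ very close to $Q(z_*)$, on the side of the values taken in $V_j$. The component of $\{Q\ne\lambda\}$ containing the $j$-th disc has its closure in $V_j$.
\end{proof}

\subsection{The contractible curves}
\begin{lemma}\label{con}
We have $\|\Qc\|_{L^1}\le C\sa^{2.09}$.
\end{lemma}

\begin{proof}
Assume $\sa>0$. Let $D$ be a disc bounded by a regular curve at level $\lambda$. Its \emph{height} $H=\max_D|Q-\lambda|$ is attained at a critical point $z_*$. In eigencoordinates $(\xi,\eta)$ centered at $z_*$, Lemma \ref{degenerate} gives
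\[
|Q-Q(z_*)|\le C\big(\sa^{1/3}\xi^2+|\xi|^3+\eta^2\big).
\]
So the rectangle $|\xi|\le c\min(H^{1/2}\sa^{-1/6},H^{1/3})$, $|\eta|\le cH^{1/2}$ does not meet $\p D$, and it lies in $D$. Since $|D|\le\sa$, we get $H\le C\sa^{7/6}$.

The set $E_\lambda$ is the disjoint union of its maximal discs. By Lemma \ref{sard}(a), the values within $\mu$ of a critical value form a set of measure at most $C\mu^{1-2/k}$. Hence the maximal discs with $H\le\tau_*$ contribute at most $C\tau_*^{1-2/k}$ to $\int|E_\lambda|\,d\lambda$. By Lemma \ref{sard}(b), at each level there are at most $C\tau_*^{-2/k}$ other maximal discs. They have area at most $\sa$, and they occur only when $\lambda$ is within $C\sa^{7/6}$ of a critical value. By \eqref{layer},
\[
\|\Qc\|_{L^1}\le C\tau_*^{1-2/k}+C\sa\,\tau_*^{-2/k}\,\sa^{\frac76(1-2/k)}\le C\sa^{2.09}. \qedhere
\]
\end{proof}

\subsection{The essential curves}
For $I\in\cO$ let $m(I):=\min_{\gamma_I}|\nabla Q|$.

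\begin{lemma}\label{mF}
\textup{(a)} On each band, $|m(I)^2-m(I')^2|\le C|F(I)-F(I')|$, and $m\to0$ at both ends.

\textup{(b)} $m\le C|F'|^{1-1/k}$.

\textup{(c)} $|F'|\le C(m^{1/4}+\sa^{1/6})$.
\end{lemma}

\begin{proof}
(a) Along the flow of $\nabla Q/|\nabla Q|^2$, the value of $Q$ changes at unit rate and $|\nabla Q|^2$ changes at a bounded rate. This gives the inequality. It also shows that the band of $I$ covers all levels within $c\,m(I)^2$ of $F(I)$, so $m$ must tend to zero at the ends.

(b) If $Q-F(I)$ has $k$ zeros on a vertical segment of length $\varrho$, then Rolle's theorem gives $|Q_y|\le\varrho^{k-1}$ on that segment. Hence each vertical line contains at most $Cm^{-1/(k-1)}$ points of $\gamma_I$ at which $|Q_y|\ge|Q_x|$. On this part of the curve $ds\le\sqrt2\,|dx|$. The other part is handled with horizontal lines. So $\gamma_I$ has length at most $Cm^{-1/(k-1)}$, and $T\le Cm^{-k/(k-1)}$. Now use \eqref{period}.

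(c) Choose $z_0\in\gamma_I$ with $|\nabla Q(z_0)|=m$, and put $\nu=m^{1/2}+\sa^{1/3}$. The number $T$ is the period of $\dot z=J\nabla Q(z)$ on $\gamma_I$, where $J$ is the rotation by $\pi/2$. The matrix $L=J\nabla^2Q(z_0)$ satisfies $L^2=-\det\nabla^2Q(z_0)\,\mathrm{Id}$, and the determinant is $O(\nu)$ by Lemma \ref{degenerate}.

Let $S=c_1\nu^{-1/2}$ with $c_1$ small. If $S<1$, then (c) follows from $|F'|\le C$. If $S\ge1$, then $|e^{tL}|\le CS$ for $0\le t\le S$. By Duhamel's formula, the displacement $w(t)=z(t)-z_0$ in the universal cover satisfies
\[
|w(t)|\le CS^2\Big(m+\sup_{[0,t]}|w|^2\Big)\le Cc_1^2\Big(\nu+\nu^{-1}\sup_{[0,t]}|w|^2\Big).
\]
By continuity, $|w|\le\nu<2\pi$ on $[0,S]$. Since $|w(T)|=2\pi$, we conclude that $T\ge S$.
\end{proof}

\subsection{Construction of the weight}
For $K\ge1$ and $I\in[y_1,y_2]$ define
\begin{equation}\label{tau}
\tau_K(I):=\inf_{I'\in[y_1,y_2]}\Big(K|F'(I')|+\Big|\int_I^{I'}|F'|\Big|\Big),\qquad \tau:=\tau_1 .
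\end{equation}
For $I\in\cO$, let $d(I)$ be the distance from $F(I)$ to the endpoints of the image of its band under $F$. The function $\tau_K$ is Lipschitz, positive on $\cO$ and zero elsewhere. Moreover,
\begin{equation}\label{tauprop}
|\tau_K'|\le|F'|,\qquad \tau_K\le K|F'|,\qquad \tau_K\uparrow d\ \text{ on $\cO$ as }K\to\infty .
\end{equation}
These facts follow from the definition, since $|F'|$ is bounded below on compact subsets of $\cO$.

\begin{lemma}\label{tausmall}
On $\cO$ we have $|F'|\le C(\tau^{1/8}+\sa^{1/6})$. Moreover, for every $\mu>0$,
\[
\int_{\{\mu/2<\tau\le\mu\}}|F'|\,dI\le C\mu^{1-5/k}.
\]
\end{lemma}

\begin{proof}
For every $I\in\cO$ there is $I'$ in the same band with
\begin{equation}\label{near}
|F(I)-F(I')|\le2\tau(I),\qquad m(I')\le C\tau(I)^{1-1/k}.
\end{equation}
Indeed, if $\tau(I)<d(I)$, take an almost minimizer in \eqref{tau} and use Lemma \ref{mF}(b). If $\tau(I)=d(I)$, take $I'$ close to the appropriate end of the band and use Lemma \ref{mF}(a). By \eqref{near} and Lemma \ref{mF}(a), $m^2\le C\tau$. The first claim now follows from Lemma \ref{mF}(c).

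The integral in the second claim equals $\int n(\lambda)\,d\lambda$, where $n(\lambda)$ is the number of labels with $F(I)=\lambda$ and $\mu/2<\tau(I)\le\mu$. We may assume $\mu\le C$. By \eqref{near} and Lemma \ref{sard}(a), $n$ vanishes outside a set of measure $C\mu^{(1-1/k)(1-2/k)}\le C\mu^{1-3/k}$.

Each curve counted by $n(\lambda)$ has $d>\mu/2$. So $|Q-\lambda|$ exceeds $\mu/2$ in the component of $\{Q\ne\lambda\}$ just above it. These components are distinct, because the curves themselves separate them. By Lemma \ref{sard}(b), $n\le C\mu^{-2/k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
Take
\[
f=\big(\sqrt\tau-\sqrt{\tau_*}\big)_+^2,\qquad \cG=\{\tau>4\tau_*\}.
\]
Then $f\le\tau\le|F'|\le C$. Also $f\ge\tau/4$ on $\cG$, and $f'^2/f\le F'^2/\tau$ on $\{\tau>\tau_*\}$. Since $\sa^{1/6}=\tau_*^{1/14}$, Lemma \ref{tausmall} gives $|F'|\le C\tau^{1/14}$ on $\{\tau>\tau_*\}$. Summing over dyadic $\mu$,
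\begin{equation}\label{finite}
\int_{\{\tau>\tau_*\}}\frac{F'^2}\tau\,dI\le C\sum_{\mu\le C}\mu^{\frac1{14}-\frac5k}\le C .
\end{equation}
So the pair is admissible. Lemma \ref{tausmall} also gives $\int_{\cO\setminus\cG}|F'|\le C\tau_*^{0.95}\le C\sa^{2.09}$. With Lemma \ref{con} we get $\|\sr\|_{L^1}\le C\sa^{2.09}$. Since $\|\sr\|_{L^\infty}\le C$ and $2.09/p_0>2.06$, the proof is complete.
\end{proof}

\section{A monotone functional for the essential curves}\label{s4}
Let $(f,\cG)$ be any admissible pair. Orient $\gamma_I(t)$ so that $\oint dx=2\pi$. By Stokes' formula $\oint(y-I)\,dx=0$, so there is a unique function $\sigma$ on $\gamma_I(t)$ with
\[
d\sigma=(y-I)\,dx,\qquad \oint_{\gamma_I(t)}\sigma\,dx=0 .
\]
The curve need not be a graph. We define
\[
\cV(t):=\int_{U_t}f(I)\,\sigma\,dz,\qquad \cE(t):=\int_{U_t}f(I)(y-I)^2\,dz+\int_\cO f(I)e(I)\,dI .
\]

\subsection{The size of the functional}
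Let $\ell_I(t):=\oint_{\gamma_I(t)}|y-I|\,ds$.

\begin{lemma}\label{Vsize}
We have
\[
|\cV(t)|\le C_Q\int_{U_t}\min(1,\ell_I)\,|\nabla Q_t|\,dz .
\]
\end{lemma}

\begin{proof}
Let $L\ge2\pi$ be the length of $\gamma=\gamma_I(t)$, and let $z_0=(x_0,y_0)$ be a lowest point of $\gamma$. The oscillation of $\sigma$ is at most $\ell_I\le CL$. Since
\[
2\pi\sigma(z_0)=-\oint(\sigma-\sigma(z_0))\,dx,
\]
we get $|\sigma(z_0)|\le L\ell_I$.

Now lift $\gamma$ to an arc from $z_0$ to $z_0+(2\pi,0)$ and integrate by parts:
\[
2\pi\sigma(z_0)=\int(x-x_0)(y-y_1)\,dx-2\pi^2(I-y_1).
\]
The arc, the two vertical segments below its endpoints and the wall $\{y=y_1\}$ bound a Jordan domain. By Green's formula this domain has area $|D_I|$, and the last integral is the integral of $x-x_0$ over it. There $|x-x_0|\le L$, so $|\sigma(z_0)|\le CL$.

Altogether $|\sigma|\le CL\min(1,\ell_I)$ on $\gamma$. We conclude with $f\le C_Q|F'|$ and the coarea formula.
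\end{proof}

\subsection{The derivative of the functional}
\begin{proposition}\label{Vmono}
If $\delta$ is small, then for all $t$,
\[
\|h\|_{L^1}\le C\cE^{1/2},\qquad \dot\cV\ge\frac\kappa4\,\cE-C\|\sr\|_{L^{p_0}}^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the identity.} Let $\mathrm D_t$ be the material derivative. Along a material curve,
\[
\mathrm D_t\big[(y-I)\,dx\big]=-\Psi_x\,dx+(y-I)\,d\Psi_y=d\big[(y-I)\Psi_y-\Psi\big].
\]
Hence $\mathrm D_t\sigma=(y-I)\Psi_y-\Psi+b(t,I)$ for some $b$. Differentiating the normalization of $\sigma$, we find
\[
0=\oint\big(\mathrm D_t\sigma\,dx+\sigma\,d\Psi_y\big)=\oint\big(\mathrm D_t\sigma-(y-I)\Psi_y\big)\,dx=2\pi b-\oint\Psi\,dx .
\]
By Stokes' formula, $\oint\Psi\,dx=2\pi\bar\Psi(I)+\int_M\chi_I\Psi_y\,dz$. Therefore
\[
\mathrm D_t\sigma=\big[\bar\Psi(I)-\bar\Psi(y)-(I-y)\bar\Psi_y(y)\big]+\frac1{2\pi}\int_M\chi_I\bar\Psi_y\,dz+(y-I)\psi_y-\psi+\frac1{2\pi}\int_M\chi_I\psi_y\,dz .
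\]
This is bounded on bounded time intervals, so we may differentiate $\cV$ under the integral in Lagrangian variables.

By \eqref{twist}, the bracket is at least $\frac\kappa2(y-I)^2$. Since $\chi_I$ has integral zero and the sign of $y-I$,
\[
\int_M\chi_I\bar\Psi_y\,dz=\int_M\chi_I\big(\bar\Psi_y(y)-\bar\Psi_y(I)\big)\,dz\ge\kappa\,e(I).
\]
Thus $\dot\cV\ge\frac\kappa2\cE+J_1-J_2+J_3$, where
\[
J_1=\int_{U_t}f(I)(y-I)\psi_y\,dz,\qquad J_2=\int_{U_t}f(I)\psi\,dz,\qquad J_3=\int_M\psi_y\Big(\int_\cO f\chi_I\,dI\Big)dz .
\]

\emph{Step 2: the error terms.} If $0\le g\le g_0$ on $\R$, then
\begin{equation}\label{bathtub}
\Big(\int g\Big)^2\le4g_0\int|\eta|\,g(\eta)\,d\eta ,
\end{equation}
because for a given mass the right side is smallest when $g=g_0$ on a centered interval. Applied on each vertical line, this gives
\begin{equation}\label{chi}
\|\chi_I\|_{L^2_xL^1_y}\le2e(I)^{1/2}.
\end{equation}
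Applied to $I\mapsto f(I)|\chi_I(z)|$ for fixed $z$, it gives $\|\int f\chi_I\,dI\|_{L^2}^2\le C\cE$. By the Cauchy-Schwarz inequality, $|J_1|+|J_3|\le C\cE^{1/2}\|\psi_y\|_{L^2}$.

To estimate $J_2$, note that
\[
f(I(z))\one_{U_t}(z)=\int_\cO f'(I')\one_{M\setminus D_{I'}(t)}(z)\,dI' .
\]
This is clear for $z\in U_t$. If $z\notin U_t$, the indicator is constant on each band, and $f'$ has integral zero on each band. It follows that $f(I)\one_{U_t}-f(y)=-\int f'\chi_{I'}\,dI'$ almost everywhere. Since $\int_Mf(y)\psi\,dz=0$, admissibility and \eqref{chi} give
\[
|J_2|\le C\|\psi\|_{L^\infty}\int|f'|\,e^{1/2}\,dI\le C\cE^{1/2}\|\psi\|_{L^\infty}.
\]

\emph{Step 3: the stream function.} In the same way,
\[
\|h\|_{L^2_xL^1_y}\le2\int_\cG|F'|\,e^{1/2}\,dI\le C\cE^{1/2},
\]
which implies the first claim. By \eqref{psi}, \eqref{split} and Lemma \ref{green}(a),
\[
\|\psi\|_{L^\infty}+\|\nabla\psi\|_{L^2}\le C\delta\big(\cE^{1/2}+\|\sr\|_{L^{p_0}}\big).
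\]
Hence $\dot\cV\ge\frac\kappa2\cE-C\delta\,\cE^{1/2}(\cE^{1/2}+\|\sr\|_{L^{p_0}})$, and the second claim follows.
\end{proof}

\section{A winding functional for a contractible curve}\label{s5}
Assume $\sa>0$. Fix a closed disc bounded by a contractible regular curve of $Q$, with area $\alpha\ge\sa/2$. Let $\Omega_t\subset\R\times[y_1,y_2]$ be a lift, continuous in $t$, of its image under $X_t$. For $z,z'\in\Omega_t$ put
\[
Z=\xi+i\eta:=(x-x')+i\,\frac{y-y'}\alpha,\qquad S(Z):=\frac{2\sin(Z/2)}Z .
\]
The entire function $S$ vanishes exactly on $2\pi\Z\setminus\{0\}$, and $\Omega_t$ is disjoint from its translates. So $S(Z)\neq0$ on the simply connected set $\Omega_t\times\Omega_t$. Let $\Theta(z,z')=-\arg S(Z)$ be the continuous branch that vanishes on the diagonal. It is smooth in time in Lagrangian variables. We define
\[
\cW(t):=\frac1\alpha\iint_{\Omega_t\times\Omega_t}\Theta(z,z')\,dz\,dz' .
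\]

We will use the odd function
\[
R(Z):=\frac{S'(Z)}{S(Z)}=\frac12\cot\frac Z2-\frac1Z,\qquad -\operatorname{Im}R=\sum_{j\ne0}\frac\eta{(\xi-2\pi j)^2+\eta^2}.
\]
Let $\rho:=\operatorname{dist}(Z,2\pi\Z)$, which depends only on the projections of $z,z'$ to $M$. From $\cot\frac Z2=\frac{\sin\xi-i\sinh\eta}{\cosh\eta-\cos\xi}$ we get
\begin{equation}\label{R}
|\operatorname{Re}R|\le\frac C\rho,\qquad |\operatorname{Im}R|\le C\Big(1+\frac1\rho\Big),\qquad \int_\R|\operatorname{Re}R|\,d\eta\le2\pi .
\end{equation}
The series shows that $-\operatorname{Im}R$ has the sign of $\eta$, and that $|\operatorname{Im}R|\ge c$ for all $\xi$ when $|\eta|\ge1/(8\pi)$.

\begin{proposition}\label{Wmono}
For all $t$,
\[
\dot\cW\ge c\,\sa^2-C\delta\,\sa^{1/p_0-1}\|h+\sr\|_{L^{p_0}},\qquad |\cW|\le C_Q\big(1+\|\nabla Q_t\|_{L^1}\big).
\]
\end{proposition}

\begin{proof}
\emph{The derivative.} Along a pair of particles,
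\[
\dot\Theta=-\operatorname{Im}R\,\big(\bar\Psi_y(y)-\bar\Psi_y(y')\big)-\operatorname{Im}R\,\big(\psi_y(z)-\psi_y(z')\big)+\frac{\operatorname{Re}R}\alpha\big(\psi_x(z)-\psi_x(z')\big).
\]
By \eqref{twist} the first term is nonnegative, and it is at least $c\alpha$ when $|y-y'|\ge\alpha/(8\pi)$. The disc projects injectively to $M$. So for each $z$ the last condition fails on a set of $z'$ of area at most $\alpha/2$. Hence the first term contributes at least $c\alpha^2$ to $\dot\cW$.

Let $\beta=\|\nabla\psi\|_{L^\infty_yL^{p_0}_x}$, and let $p_0'$ be the conjugate exponent. For fixed $y$ and $z'$ we have $\|\rho^{-1}\|_{L^{p_0'}_x}\le C|\eta|^{-1/p_0}$. Therefore, uniformly in $z'$,
\[
\int_M\frac{|\nabla\psi(z)|}\rho\,dz\le C\beta\,\alpha^{1/p_0}\int_{y_1}^{y_2}|y-y'|^{-1/p_0}\,dy\le C\beta\,\alpha^{1/p_0}.
\]
By \eqref{R} and the symmetry in $z,z'$, the other two terms contribute at most $C\beta+C\beta\alpha^{1/p_0-1}\le C\beta\alpha^{1/p_0-1}$. Finally, $\beta\le C\delta\|h+\sr\|_{L^{p_0}}$ by \eqref{psi} and Lemma \ref{green}(b).

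\emph{The size.} Our disc is surrounded by a family of contractible regular curves of $Q$, whose levels fill an interval. By the coarea formula, the image under $X_t$ of one of them has length $L\le C_Q\|\nabla Q_t\|_{L^1}$. Let $\Omega'\supset\Omega_t$ be the lift of the disc that it bounds. The function $\Theta$ extends continuously to $\Omega'\times\Omega'$.

Fix $z'$ and move the first argument from $z'$ to $z$ inside $\Omega'$: vertically up to $\p\Omega'$, along $\p\Omega'$, and vertically down. By \eqref{R}, each vertical segment changes $\Theta$ by at most $2\pi$. Hence
\[
|\Theta(z,z')|\le4\pi+C_Q\oint_{\p\Omega'}\Big(1+\frac1\rho\Big)ds .
\]
Since $1/\rho$ is integrable in $z'$, uniformly in the first argument, we get $|\cW|\le C_Q(1+L)$.
\end{proof}

\section{Main theorem}\label{s6}

\subsection{Proof of Theorem \ref{main} with contractible curves}
Suppose $\sa>0$. Take the pair given by Proposition \ref{weight} and put $\Lambda=\sa^{4.12}$, so that $\|\sr\|_{L^{p_0}}^2\le C\Lambda$. Proposition \ref{Vmono} gives
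\begin{equation}\label{EV}
\cE\le\frac4\kappa\,\dot\cV+C\Lambda .
\end{equation}
It also gives $\|h\|_{L^{p_0}}\le C\cE^{1/(2p_0)}$, because $\|h\|_{L^\infty}\le C$. Hence
\[
\|h+\sr\|_{L^{p_0}}\le C\Lambda^{1/(2p_0)}\Big(1+\frac\cE\Lambda\Big).
\]
Now $\sa^{1/p_0-1}\Lambda^{1/(2p_0)}=\sa^{3.06/p_0-1}\le C\sa^2$. So Proposition \ref{Wmono} yields
\[
\dot\cW\ge c\,\sa^2-C\delta\,\sa^2\Big(1+\frac\cE\Lambda\Big).
\]
Combining this with \eqref{EV}, we find a constant $C_2$ such that
\[
\frac d{dt}\Big(\cW+\frac{C_2\,\delta\,\sa^2}\Lambda\,\cV\Big)\ge(c-C\delta)\,\sa^2 .
\]
The right side is positive if $\delta$ is small, independently of $\sa$. By Lemma \ref{Vsize} and Proposition \ref{Wmono}, the quantity being differentiated is bounded in absolute value by $C_Q(1+\|\nabla Q_t\|_{L^1})$. Integrating from $0$ to $t$ proves (ii), and hence (i) in this case.

\subsection{Proof of Theorem \ref{main} without contractible curves}\label{laminar}
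Suppose $\sa=0$. We use only that there is an admissible pair with $\cG=\cO$. Then $\sr=0$. Put $\omega_*=2A+\delta\Phi(y)$, so that $\omega-\omega_*=\delta h$. By Proposition \ref{Vmono},
\begin{equation}\label{lyap}
\dot\cV\ge\frac\kappa4\,\cE\ge c\,\|h\|_{L^1}^2 .
\end{equation}
Integrating and using Lemma \ref{Vsize}, we obtain the inequality in (iii). The angular momentum $\int r^2\omega$ is conserved. If it differs from $\int r^2\omega_*$, then $\|\omega(t)-\omega_*\|_{L^1}$ is bounded below, and the growth is at least linear.

To prove (i), suppose that $\|\nabla Q_t\|_{L^p}$ is bounded on $\R$ for some $p\in(1,\infty)$, and let $p'$ be the conjugate exponent. Then $\cV$ is bounded, so $\cE$ is integrable on $\R$ by \eqref{lyap}. Choose $t_n^\pm\to\pm\infty$ with $\cE(t_n^\pm)\to0$.

Since $f>0$ on $\cO$, along these sequences $y-I\to0$ in measure on $U_t$, and therefore in $L^{p'}$. By the coarea formula and H\"older's inequality,
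\[
\int_\cO|F'|\,\ell_I\,dI=\int_{U_t}|y-I|\,|\nabla Q_t|\,dz\to0 .
\]
So $\ell_I\to0$ in measure on $\cO$, and $\min(1,\ell_I)\to0$ in $L^{p'}$. Lemma \ref{Vsize} now gives $\cV(t_n^\pm)\to0$. By \eqref{lyap}, $h$ vanishes identically, that is, $\omega_0=\omega_*$ is radial. \qed

\subsection{Proof of Theorem \ref{sharp}}
Here $\sa=0$, and the bands correspond to the components of $\{\nabla Q\neq0\}$, so there are at most $N$ of them. By Section \ref{laminar}, it suffices to find an admissible pair with $\cG=\cO$. We may assume $s=3/2+\vartheta$ with $0<\vartheta<1$.

Since $\int_\T\|Q(x,\cdot)\|_{H^s}^2\,dx\le C$, there is a set $G\subset\T$ with $|G|\ge\pi$ such that $\|Q(x,\cdot)\|_{C^{1,\vartheta}}\le C$ for $x\in G$. Let $(x,y)\in\gamma_I$ with $x\in G$ and $\mu:=|Q_y(x,y)|>0$. Then $|Q_y|\ge\mu/2$ on the vertical segment of length $c\mu^{1/\vartheta}$ centered at this point. The segment does not reach $\p M$, where $Q_y=0$, and it stays in one component of $\{\nabla Q\ne0\}$. Hence $d(I)\ge c\mu^{1+1/\vartheta}$.

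Every vertical line meets $\gamma_I$, almost always transversally, and $ds/|\nabla Q|=|dx|/|Q_y|$ at such points. It follows that $T(I)\ge c\,d(I)^{-\vartheta/(1+\vartheta)}$. By \eqref{period}, $|F'|\le Cd^{\vartheta/(1+\vartheta)}$. Taking $F$ as the variable of integration on each band,
\[
\int_\cO\frac{F'^2}d\,dI\le CN\int_0^C\lambda^{\frac\vartheta{1+\vartheta}-1}\,d\lambda\le C .
\]

Next, apply \eqref{finite} to $Q/\|Q\|_{C^k}$, for which $\tau_*=0$. (If $Q=0$ there is nothing to prove.) It shows that $F'^2/\tau$ is integrable on $\cO$. By \eqref{tauprop} and dominated convergence, there is $K$, depending on $Q$, such that
\[
\int_\cO\frac{F'^2}{\tau_K}\,dI\le\int_\cO\frac{F'^2}d\,dI+1\le C .
\]
Since $\tau_K\le d\le C$, it follows from \eqref{tauprop} that $(\tau_K,\cO)$ is admissible. \qed

\section{Appendix}

\subsection{Estimates for the stream function}
\begin{lemma}\label{green}
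Let $g$ be bounded and $\phi=\Delta^{-1}g$.

\textup{(a)} $\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^2}\le C\min\big(\|g\|_{L^2_xL^1_y},\|g\|_{L^{p_0}}\big)$.

\textup{(b)} $\|\nabla\phi\|_{L^\infty_yL^{p_0}_x}\le C\|g\|_{L^{p_0}}$.

\noindent The same bounds hold for $(1-P)\phi$.
\end{lemma}

\begin{proof}
The Dirichlet Green function satisfies the standard bounds $|G(z,z')|\le C\log(C/|z-z'|)$ and $|\nabla_zG(z,z')|\le C/|z-z'|$. The first one, together with $|z-z'|\ge|x-x'|$ and H\"older's inequality, gives the $L^\infty$ bounds in (a). Then $\|\nabla\phi\|_{L^2}^2\le C\|\phi\|_{L^\infty}\|g\|_{L^1}$. For (b), Young's inequality in $x$ gives
\[
\|\nabla\phi(\cdot,y)\|_{L^{p_0}}\le C\int_{y_1}^{y_2}\log\frac C{|y-y'|}\,\|g(\cdot,y')\|_{L^{p_0}}\,dy'\le C\|g\|_{L^{p_0}} .
\]
The projection $P$ commutes with $\nabla$ and is bounded in the norms on the left.
\end{proof}

\subsection{Critical values and nodal components}
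\begin{lemma}\label{sard}
Let $\|Q\|_{C^k}\le1$ and $0<\mu\le C$.

\textup{(a)} The set $Q(\{|\nabla Q|\le\mu\})$ can be covered by $C\mu^{-2/k}$ intervals of length $\mu$.

\textup{(b)} For each $\lambda$, at most $C\mu^{-2/k}$ components of $\{Q\ne\lambda\}$ contain a point where $|Q-\lambda|\ge\mu$.
\end{lemma}

\begin{proof}
Part (a) is Yomdin's quantitative Sard theorem \cite{Yo,YC} for a function of two variables.

Part (b) is a simple case of the coarse nodal count of \cite{BP}. Cut $M$ into $C\mu^{-2/k}$ rectangles, on each of which $Q$ differs by at most $\mu/4$ from a polynomial $\Pi$ of degree less than $k$. In each rectangle the semialgebraic set $\{|\Pi-\lambda|>\mu/2\}$ has at most $C$ components. Each of them lies in a single component of $\{Q\neq\lambda\}$, and together they cover $\{|Q-\lambda|\ge\mu\}$.
\end{proof}

\end{document}
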